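\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\pair}{cap}
\DeclareMathOperator{\ev}{ev}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}

\title[Linear images of homogeneous self-affine measures]{Every linear image of a diagonalisable homogeneous self-affine measure is exact-dimensional}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
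A theorem of Feng states that ergodic measures on self-affine sets are exact-dimensional. Their projections need not be. For self-affine measures, Feng and Xie showed that any given projection is exact-dimensional for almost every choice of translations. We prove that if the affinities share a linear part which is diagonalisable over $\mathbb{C}$, then this holds for all translations and all projections, in every dimension. No separation or non-resonance condition is required. We also give an entropy formula for the dimension of the projection. The results apply in particular to arbitrary finite convolutions of such measures.
\end{abstract}
\maketitle

\section{Introduction}

Let $T_ix=A_ix+v_i$, $1\leq i\leq N$, be invertible affine maps of $\R^d$ which contract some norm, and let $(p_1,\ldots,p_N)$ be a positive probability vector. There is a unique Borel probability measure $\mu$ such that $\mu=\sum_i p_i(T_i)_*\mu$, called a \emph{self-affine measure}. We call $\mu$ \emph{homogeneous} if all of the $A_i$ equal a single matrix $A$. In that case $\mu$ is the law of the series $\sum_{k\geq0}A^k\dd_k$, whose \emph{digits} $\dd_k$ are independent with law $\sum_ip_i\delta_{v_i}$. A probability measure $\nu$ on $\R^m$ is \emph{exact-dimensional} if there is a constant $\dim\nu$ such that
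\[\lim_{r\to0}\frac{\log\nu(\mathbf{B}(y,r))}{\log r}=\dim\nu\]
for $\nu$-a.e.\ $y$, where $\mathbf{B}(y,r)$ denotes the closed ball.

Following work of Feng and Hu \cite{FH} and of B\'ar\'any and K\"aenm\"aki \cite{BK}, D.-J.~Feng \cite{Fe} proved that every self-affine measure is exact-dimensional, and that this remains true when the maps are chosen according to any ergodic process. The property does not automatically pass to linear images: Feng and Xie \cite{FX} and Morris and Sert \cite{MS} constructed ergodic measures on self-affine sets with projections which are not exact-dimensional. On the other hand it is shown in \cite{FX} that any fixed projection of a self-affine measure is exact-dimensional for Lebesgue almost every $(v_1,\ldots,v_N)$, provided that $\max_i\|A_i\|<\frac12$. This leaves the question of whether \emph{every} linear image of a self-affine measure is exact-dimensional. Since a product of self-affine measures is self-affine, the question includes the corresponding one for convolutions.

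Positive answers have mostly been obtained by showing that the image attains the trivial upper bound, namely the smaller of $\dim\mu$ and the rank of the map. This has been done for self-similar measures with large rotation groups \cite{AS,FJ,HS}, for convolutions and planar diagonal systems under irrationality conditions on the contraction ratios \cite{FFS,HS,Py}, and for strongly irreducible planar systems \cite{BHR}. Related recent results in higher dimensions may be found in \cite{BKK,LPZ}. In another direction, the dimension of an arbitrary self-similar measure on the line was determined this year by OpenAI \cite{OA} and by Kittle and Kogler \cite{KK}, removing the separation hypothesis from a theorem of Hochman \cite{Ho14}. Rapaport \cite{Ra} has since treated diagonal self-affine systems without exact overlaps in any co-ordinate.

These results do not cover a general linear image, which may fail to attain the trivial bound and need not be self-affine. In this article we answer the question for homogeneous systems with diagonalisable linear part.

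\begin{theorem}\label{th:exact}
Let $\mu$ be a homogeneous self-affine measure on $\R^d$ whose linear part is diagonalisable over $\mathbb{C}$. Then $Q_*\mu$ is exact-dimensional for every linear map $Q\colon\R^d\to\R^m$. Moreover the convolution of any finite number of such measures, with possibly different linear parts, is exact-dimensional.
\end{theorem}

This class contains all homogeneous self-similar measures and all Bernoulli measures on Bedford--McMullen carpets and sponges. Theorem \ref{th:exact} follows from a formula for $\dim Q_*\mu$ which we state in the next section. For projections to a line the formula is simple enough to give here.

Let $e^{-\chi_1}>\cdots>e^{-\chi_r}$ be the distinct moduli of the eigenvalues of $A$. Let $\R^d=\bigoplus_iE_i$ be the corresponding invariant splitting, with projections $P_i$. We choose the inner product on $\R^d$ so that this splitting is orthogonal and each $R_i:=e^{\chi_i}A|_{E_i}$ is an isometry. The term $A^kP_i\dd_k$ has size $O(e^{-\chi_ik})$, so the part of the series which is visible at scale $e^{-n}$ is
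\[S_n:=\sum_{i=1}^r\ \sum_{0\leq k<n/\chi_i}A^kP_i\dd_k.\]
We write $H$ for Shannon entropy, and all logarithms are natural.

\begin{theorem}\label{th:line}
Let $\mu$ be as in Theorem \ref{th:exact}. For every linear $Q\colon\R^d\to\R$,
\[\dim Q_*\mu=\min\Big\{1,\ \limsup_{n\to\infty}\frac1nH(QS_n)\Big\}.\]
If $Q$ is injective on the support of every $S_n$ then $\dim Q_*\mu=\min\{1,\dim\mu\}$. In particular this equality holds for all $Q$ outside a countable union of hyperplanes.
\end{theorem}

The last statement may be compared with a theorem of Wu \cite{Wu}, according to which a planar self-similar measure has at most countably many exceptional projections.

The main difficulty is that a single digit $\dd_k$ acts at several widely separated scales $e^{-\chi_ik}$. At each of them the projection adds it to other digits, which act in turn at further scales. When some of the ratios $\chi_i/\chi_j$ are rational this produces long chains of interactions, and we will see in \S\ref{se:example} that chains of every length can contribute to the dimension. Our control of these chains uses homogeneity, and our analysis of a short range of scales uses diagonalisability. We do not settle the question when either hypothesis is removed.

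\section{A formula for the dimension}\label{se:formula}

Fix $\mu$ and $Q$ as in Theorem \ref{th:exact}, and put $Y:=Q\sum_kA^k\dd_k$. A \emph{profile} is a non-decreasing right-continuous family $W=(W(s))_{s\geq0}$ of linear subspaces of $\R^m$ with $W(s)=\R^m$ for large $s$. One should think of $W(s)$ as the set of directions which are ignored from scale $e^{-ns}$ onwards. Let $\Lambda_W$ be the symmetric operator whose eigenspaces with eigenvalue at most $s$ span $W(s)$, and let
\[|W|:=\operatorname{tr}\Lambda_W=\int_0^\infty\operatorname{codim}W(s)\,ds.\]
Writing $\pi_U$ for orthogonal projection onto $U$, and letting $n$ range over the positive reals, we define
\[S_n^W:=\sum_{i=1}^r\sum_{k\geq0}\pi_{W(\chi_ik/n)^\perp}QA^kP_i\dd_k,\qquad h(W):=\limsup_{n\to\infty}\frac1nH\big(S_n^W\big).\]
Only finitely many terms of $S_n^W$ are nonzero. Our main result is the following.

\begin{theorem}\label{th:main}
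The measure $Q_*\mu$ is exact-dimensional, and
\begin{equation}\label{eq:main}\dim Q_*\mu=\inf_W\Big\{h(W)+\int_0^1\dim W(s)\,ds\Big\},\end{equation}
where the infimum is over all profiles with $W(1)=\R^m$.
\end{theorem}

\begin{remark}
1. The quantity $h(W)$ records only exact coincidences between finite sums. Thus \eqref{eq:main} says that dimension is lost only through exact coincidences and through the filling of subspaces.

2. For $d=m=1$ this is the homogeneous case of the theorem of \cite{KK,OA}. We use a lemma from \cite{KK} and adapt two arguments from \cite{OA}, as indicated below.
\end{remark}

Theorem \ref{th:exact} follows at once. Indeed, a product of measures in the class of that theorem belongs to the same class, with block diagonal linear part, and a convolution is a linear image of a product.

The rest of the article is arranged as follows. In \S\ref{se:prelim} we collect some facts on entropy and reduce Theorem \ref{th:main} to the calculation of an entropy limit. In \S\ref{se:local} we prove a lower bound for sums of independent terms, each of which acts at only one scale in each component of the ambient space. In \S\ref{se:global} we divide the passage from scale $1$ to scale $e^{-n}$ into finitely many steps to which that bound applies. An example is examined in \S\ref{se:example}, and Theorem \ref{th:line} is proved in \S\ref{se:line}.

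\section{Preliminaries}\label{se:prelim}

\subsection{Entropy at a given resolution}
Let $X$ be a bounded random vector in a Euclidean space, $Z$ an independent standard Gaussian vector and $\Gamma$ an invertible linear map. With $I$ denoting mutual information and $\mathbf{h}$ differential entropy, we put
\[H(X;\Gamma):=I(X;X+\Gamma Z)=\mathbf{h}(X+\Gamma Z)-\mathbf{h}(\Gamma Z).\]
We will use the following standard properties, often without comment.
\begin{enumerate}[(E1)]
\item Up to a constant depending only on the dimension, $H(X;\Gamma)$ is the entropy of the cell containing $\Gamma^{-1}X$ in any grid of unit cubes. In particular it changes by $O(1)$ when $\Gamma^{-1}X$ is perturbed by a bounded amount.
\item Conditioning on a random variable $\zeta$ and averaging cannot increase $H(X;\Gamma)$, and decreases it by at most $H(\zeta)$.
\item If $\Gamma\Gamma^\top\leq\Gamma'\Gamma'^\top$ and $G$ is an independent centred Gaussian vector with covariance $\Gamma'\Gamma'^\top-\Gamma\Gamma^\top$, then
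\[0\leq H(X;\Gamma)-H(X;\Gamma')=\log\Big|\frac{\det\Gamma'}{\det\Gamma}\Big|-I(G;X+\Gamma Z+G).\]
Since mutual information is convex in the channel, this difference is concave in the law of $X$. It is also translation invariant, so it does not decrease when an independent vector is added to $X$.
\end{enumerate}

Fix $0<s_1<\cdots<s_q$. A \emph{graded space} is a Euclidean space with an orthogonal splitting $V=\bigoplus_jV_j$. On every graded space we let $B^t$ act as $e^{-s_jt}$ on the $j$th summand. Subspaces invariant under all $B^t$, and linear maps commuting with all $B^t$, are called \emph{graded}. For a graded subspace $U=\bigoplus_jU_j$ we put $\vol U:=\sum_js_j\dim U_j$. We abbreviate $H_t(X):=H(X;B^t)$ and $H_\infty(X):=H(X)$, and we write $\cK_V:=\{w\in V\colon1\leq|w|\leq e^{s_q}\}$.

\subsection{Entropy and pairs of nearby points}
We need the following inequality of Kittle and Kogler.

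\begin{lemma}[{\cite[Lemma 2.2]{KK}}]\label{le:KK}
Let $y,z$ be independent finitely supported real random variables, with independent copies $y',z'$. Then
\[\int_\R H\big(\mathbf{1}_{\{y\leq a\}}\mid y+z\big)\,da\leq9\big(\E|y-y'|+\E|z-z'|\big).\]
\end{lemma}

For a finitely supported $X$ and a set $\cK$, let $\pair(X,\cK)$ be the maximum of $\mathbb{P}(X'-X''\in\cK)$ over exchangeable pairs $(X',X'')$ whose members have the law of $X$. The next lemma is an anisotropic version of \cite[Lemma 3.2]{OA}. Its proof combines the argument given there with that of \cite[Theorem 1.3]{KK}.

\begin{lemma}\label{le:pairs}
For each graded space $V$ there is $C>0$ with the following property. If $X_1,\ldots,X_k$ are independent copies of a finitely supported $X\in V$, and $t_0<t_1$ are integers or $t_1=\infty$, then
\[H_{t_1}(X)-H_{t_0}(X)\leq\frac1kH(X_1+\cdots+X_k)+Ck\Big(1+\sum_{u\in\Z\cap[t_0,t_1]}\pair(X,B^u\cK_V)\Big).\]
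\end{lemma}

\begin{proof}
We may assume that $t_1<\infty$. For each integer $t$ take a grid of half-open cubes of diameter $1$, translate it uniformly at random, independently for different $t$, and apply $B^t$. Entropies below are computed for fixed grids and then averaged. Let $\mathcal{C}_t$ record the cells containing $X$ in the grids numbered $t_0,\ldots,t$. Let $\mathbf{C}_t$ record the same for all of $X_1,\ldots,X_k$, and put $\Sigma:=\sum_iX_i$. Then
\[kH(\mathcal{C}_{t_1}\mid\mathcal{C}_{t_0})\leq H(\Sigma)+\sum_{t=t_0}^{t_1-1}H(\mathbf{C}_{t+1}\mid\mathbf{C}_t,\Sigma).\]
Let $X'$ be a conditionally independent copy of $X$ given $\mathcal{C}_t$, and let $\delta_t:=\E|B^{-t}(X-X')|$. Given $\mathbf{C}_t$ the $X_i$ are independent. The next cell of $X_i$ is determined by comparing each co-ordinate of $B^{-t-1}X_i$ with the points of a randomly translated arithmetic progression. By subadditivity of entropy, averaging over the translation, and Lemma \ref{le:KK}, each co-ordinate of each $X_i$ contributes $O(k\delta_t)$. Hence $H(\mathbf{C}_{t+1}\mid\mathbf{C}_t,\Sigma)=O(k^2\delta_t)$.

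We have $|B^{-t}(X-X')|<1$. If $X\neq X'$ then $X-X'\in B^u\cK_V$ for some integer $u>t$, and so
\[\delta_t\leq e^{s_q}\sum_{u>t}e^{-s_1(u-t)}\pair(X,B^u\cK_V).\]
We sum over $t$, bound the capacities with $u>t_1$ by $1$, and apply (E1).
\end{proof}

\subsection{From entropy to local dimension}

\begin{lemma}\label{le:conc}
If $\frac1nH(Y;e^{-n})\to\alpha$, then $\nu:=Q_*\mu$ is exact-dimensional with dimension $\alpha$.
\end{lemma}

\begin{proof}
A ball of radius $3r$ in $\R^m$ is covered by a bounded number $C$ of sets of diameter $r$. By Fubini's theorem, all probability measures $\nu_1,\nu_2$ therefore satisfy
\begin{equation}\label{eq:cover}\int\frac{\nu_1(\mathbf{B}(y,3r))}{\nu_2(\mathbf{B}(y,r))}\,d\nu_2(y)\leq C.\end{equation}
Let $r:=e^{-n}$ and $f_n:=-\log\nu(\mathbf{B}(Y,r))$. The usual comparison of balls with grid cells gives $\E f_n=H(Y;e^{-n})+O(1)$. Choose $K=O(n)$ such that $Y^{(K)}:=\sum_{k<K}QA^k\dd_k$ is always within $r$ of $Y$. We regard $f_n$ as a function of the $K+1$ independent variables $\dd_0,\ldots,\dd_{K-1},(\dd_k)_{k\geq K}$.

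For $k<K$ let $\nu^{(k)}$ be the law of $Y^{(k)}:=Y-QA^k\dd_k$, and put $f^{(k)}:=-\log\nu^{(k)}(\mathbf{B}(Y^{(k)},r))$. Then $f_n-f^{(k)}\leq-\log\min_ip_i$. Applying \eqref{eq:cover} to $\nu$ and the conditional law of $Y$ given $\dd_k$ gives $\E e^{f^{(k)}-f_n}\leq C$. Similarly $f^{(K)}:=-\log\nu(\mathbf{B}(Y^{(K)},2r))$ satisfies $f_n\geq f^{(K)}$ and $\E e^{f_n-f^{(K)}}\leq C$. Each $f^{(k)}$ omits the corresponding variable, so the Efron--Stein inequality \cite[Theorem 3.1]{BLM} gives
\[\operatorname{Var}f_n\leq\sum_{k=0}^K\E\big(f_n-f^{(k)}\big)^2=O(n).\]
By Chebyshev's inequality and the Borel--Cantelli lemma, $f_n/n\to\alpha$ almost surely along the squares. Since $f_n$ is monotone in $n$, the result follows.
\end{proof}

\section{Proof of Theorem \ref{th:main}: the local part}\label{se:local}

A \emph{system of strands} on a graded space $V$ consists of the following objects, for each $e$ in a finite index set:
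\begin{itemize}
\item a number $c_e>0$, a graded space $F_e$, and a graded map $Q_e\colon F_e\to V$;
\item a graded orthogonal map $R_e$ of $F_e$ such that the closed group $K_e$ generated by $R_e$ is connected;
\item an i.i.d.\ sequence $(\xi_{e,l},\eta_{e,l})_{l\in\Z}$ of finitely supported pairs, with $\xi_{e,l}\in F_e$.
\end{itemize}
We require the sequences for different $e$ to be independent, and $c_e/c_{e'}$ to be irrational for $e\neq e'$. The $\eta_{e,l}$ are called \emph{marks}. Throughout this section all entropies, capacities and total variation distances are computed conditionally on the marks and then averaged.

For a graded subspace $U\subseteq V$ let $\widehat{U}_e:=\{x\in F_e\colon Q_eK_ex\subseteq U\}$, and define
\[h_e(U):=\lim_{N\to\infty}\frac{1}{c_eN}H\Big(\sum_{l=0}^{N-1}B^{c_el}R_e^l\xi_{e,l}\bmod\widehat{U}_e\Big).\]
By subadditivity the limit exists and is an infimum. This section is devoted to the following statement.

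\begin{proposition}\label{pr:local}
For every system of strands there is a graded subspace $U$ such that
\[\liminf_{\ell\to\infty}\ \inf_{\tau\in\R}\ \frac1\ell H_{\tau+\ell}\Big(\sum_e\sum_{\tau\leq c_el<\tau+\ell}B^{c_el}Q_eR_e^l\xi_{e,l}\Big)\geq\vol U+\sum_eh_e(U).\]
\end{proposition}

Let $\Theta_e$ be the quotient of $\R\times K_e$ by the subgroup generated by $(c_e,R_e)$. Let $T^\tau$ be translation by $(-\tau,\mathrm{id})$ in every factor of $\prod_e\Theta_e$, and let $\Theta$ be the closure of the orbit of the identity. Then $\Theta$ is a torus, on which the flow is uniquely ergodic with invariant probability measure $d\theta$. We represent $\theta\in\Theta$ by $(o_e,k_e)_e$ with $0\leq o_e<c_e$. For an interval $J$ which is bounded below we put
\[\Sigma_J(\theta):=\sum_e\ \sum_{l\colon o_e+c_el\in J}B^{o_e+c_el}Q_ek_eR_e^l\xi_{e,l},\qquad\Sigma_k(\theta):=\Sigma_{[-k,\infty)}(\theta).\]
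After re-indexing the sequences,
\begin{equation}\label{eq:shift}\Sigma_{J+\tau}(\theta)=B^\tau\Sigma_J(T^\tau\theta).\end{equation}
Define $a(t):=\int H_t(\Sigma_0(\theta))\,d\theta$. For $t<t'$, \eqref{eq:shift} gives
\begin{equation}\label{eq:a}a(k+t')-a(k+t)=\int\big(H_{t'}(\Sigma_k)-H_t(\Sigma_k)\big)\,d\theta.\end{equation}
By (E3) this is bounded and non-decreasing in $k$. Hence $\alpha:=\lim_{t\to\infty}a(t)/t$ exists, and \eqref{eq:a} increases to $(t'-t)\alpha$.

The first lemma is a form of the local entropy averages argument of \cite{HS}.

\begin{lemma}\label{le:unif}
The left-hand side in Proposition \ref{pr:local} is at least $\alpha$.
\end{lemma}

\begin{proof}
By \eqref{eq:shift} and (E1) it suffices to bound $H_\ell(\Sigma_0(\theta))$ from below uniformly in $\theta$. Fix $M>0$ and let $f(\theta):=H_M(\Sigma_0(\theta))$. This function is bounded, and it is continuous off the closed null set where some $o_e$ vanishes. Discarding the independent summand $\Sigma_{[0,t)}$, we find for $t\geq0$ that
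\[H_{t+M}(\Sigma_0(\theta))-H_t(\Sigma_0(\theta))\geq f(T^t\theta)-O(1),\]
with a constant independent of $M$. The integral of the left-hand side over $0\leq t\leq\ell-M$ is at most $MH_\ell(\Sigma_0(\theta))$. By unique ergodicity the required limit inferior is at least $(a(M)-O(1))/M$. Now let $M\to\infty$.
\end{proof}

It remains to prove that
\begin{equation}\label{eq:goal}\alpha\geq\vol U+\sum_eh_e(U)\quad\text{for some graded }U.\end{equation}
We begin by constructing an analogue of Hochman's saturated subspaces \cite{Ho15}. Let $\psi_{M,k}(\theta,w)$ be the total variation distance between the laws of $\Sigma_k(\theta)+B^MZ$ and $\Sigma_k(\theta)+B^MZ+w$. It is non-increasing in $k$ and non-decreasing in $M$. As a function of $w$ it is even, subadditive, and Lipschitz uniformly in $k$. Put $\psi_M:=\lim_{k\to\infty}\psi_{M,k}$ and
\[U(\theta):=\{w\in V\colon\psi_M(\theta,w)=0\text{ for all }M\}.\]
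This is a closed subgroup depending measurably on $\theta$, and $U(T^\tau\theta)=B^{-\tau}U(\theta)$ by \eqref{eq:shift}.

For $\tau>0$, the map $B^{-\tau}$ multiplies the least distance between distinct connected components of a closed subgroup by at least $e^{s_1\tau}$. By Poincar\'e recurrence $U(\theta)$ is therefore almost surely connected, so it is a subspace. Since $B^{-\tau}$ is diagonal with positive entries, $B^{-\tau}U(\theta)$ converges to a graded subspace as $\tau\to\infty$. By recurrence again, $U(\theta)$ equals this limit. It is thus invariant under the flow, and by ergodicity it is almost everywhere equal to a fixed graded subspace $U_0$.

\begin{lemma}\label{le:sat}
Let $\alpha'$ be the value of $\alpha$ for the system on $U_0^\perp$ obtained by replacing each $Q_e$ with $\pi_{U_0^\perp}Q_e$. Then $\alpha\geq\vol U_0+\alpha'$.
\end{lemma}

\begin{proof}
Fix $M>0$, and let $\Gamma$ act as the identity on $U_0$ and as $B^M$ on $U_0^\perp$. By (E3),
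\[H_M(\Sigma_k)-H(\Sigma_k;\Gamma)=M\vol U_0-I(G;\Sigma_k+B^MZ+G),\]
where $G$ is a Gaussian vector in $U_0$. The last term is at most the average, over values $w$ of $G$, of the relative entropy of $\Sigma_k+B^MZ+w$ with respect to $\Sigma_k+B^MZ$. By data processing this relative entropy is at most $|B^{-M}w|^2/2$, and the corresponding density $f$ satisfies $\int f^2\leq\exp(|B^{-M}w|^2)$. Since $f\log f-f+1=O(|f-1|^{3/2})$, the Cauchy--Schwarz inequality bounds the relative entropy by $O_{M,w}(\psi_{M,k}(\theta,w)^{1/2})$. By dominated convergence the integral of the mutual information over $\Theta$ tends to zero as $k\to\infty$.

For $k\geq0$ we also have
\[H(\Sigma_k;\Gamma)-H_0(\Sigma_k)\geq H(\Sigma_0;\Gamma)-H_0(\Sigma_0)\geq H_M\big(\pi_{U_0^\perp}\Sigma_0\big)-O(1).\]
Adding the two estimates, integrating and using \eqref{eq:a}, we obtain
\[M\alpha\geq M\vol U_0+\int H_M\big(\pi_{U_0^\perp}\Sigma_0\big)\,d\theta-O(1).\]
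Divide by $M$ and let $M\to\infty$.
\end{proof}

\begin{lemma}\label{le:unsat}
If $U_0=\{0\}$ then $\alpha\geq\sum_eh_e(\{0\})$.
\end{lemma}

\begin{proof}
Projecting each $\xi_{e,l}$ to the orthogonal complement of $\widehat{\{0\}}_e$ changes neither side. We may therefore assume that $Q_eK_ex=\{0\}$ only for $x=0$. Let $F:=\bigoplus_eF_e$. For large integers $\ell$ define
\[X:=\Big(\sum_{0\leq l<\lfloor\ell/c_e\rfloor}B^{c_el}R_e^l\xi_{e,l}\Big)_e\in F,\qquad\ev_\theta x:=\sum_eB^{o_e}Q_ek_ex_e\in V.\]
The map $\ev_\theta$ is graded, and $\ev_\theta X$ is a subsum of $\Sigma_{[0,\ell)}(\theta)$ with $B^{-\ell}(\Sigma_0-\ev_\theta X)=O(1)$. Hence
\begin{equation}\label{eq:start}\int H_\ell(\ev_\theta X)\,d\theta=\alpha\ell+o(\ell),\qquad H(X)\geq\ell\sum_eh_e(\{0\})-O(1).\end{equation}
A sum of $k$ conditionally independent copies of $X$ is determined by how often each value of each $\xi_{e,l}$ occurs among them, so its entropy is $O(\ell\log(k+1))$. The same holds for $\ev_\theta X$. In Lemma \ref{le:pairs} we may thus let $\ell\to\infty$ and then $k\to\infty$: for either vector, a bound $o(\ell)$ for the sum of capacities gives a bound $o(\ell)$ for the entropy difference.

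\emph{Step 1: a bound on capacities.} We claim that for every compact $\cK\subset V\setminus\{0\}$ and $\delta>0$ there is $\Theta_0\subseteq\Theta$ of measure greater than $1-\delta$ such that
\begin{equation}\label{eq:gain}\sum_{u=\ell}^\infty\int\mathbf{1}_{\Theta_0}(T^u\theta)\pair(\ev_\theta X,B^u\cK)\,d\theta=o(\ell).\end{equation}
We adapt the two-point entropy gain of \cite[\S2]{OA}. Let $\Theta_0$ be the set of $\theta$ such that $\psi_M(\theta,\cdot)>1/M$ on $\cK$. Since $U_0=\{0\}$ and $\cK$ is compact, its measure tends to $1$ as $M\to\infty$. Put $\Phi_u:=H_{u+M}-H_{u-M}$ and $\Sigma:=\Sigma_{[\ell,\infty)}(\theta)$, and let $\beta\in\{0,1\}$ be an independent fair bit. If $T^u\theta\in\Theta_0$ and $w\in B^u\cK$, then for large $M$
\begin{align*}
\Phi_u(\Sigma+\beta w)-\Phi_u(\Sigma)&=I(\beta;\Sigma+\beta w+B^{u+M}Z)-I(\beta;\Sigma+\beta w+B^{u-M}Z)\\
&\geq\frac{1}{2M^2}-\frac18|B^{M-u}w|^2\geq\frac1{4M^2}.
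\end{align*}
Here we used Pinsker's inequality and \eqref{eq:shift} for the first term, and the Gaussian channel bound for the second. For any other $w$ the left-hand side is non-negative. We now fix $M$.

An exchangeable pair expresses the law of $\ev_\theta X$ as a mixture of translates of the laws of vectors $\beta w$. Moreover $X$ and its marks are independent of $\Sigma$ and its marks. By (E3), therefore,
\[\Phi_u(\Sigma_0)-\Phi_u(\Sigma)\geq\Phi_u(\Sigma+\ev_\theta X)-\Phi_u(\Sigma)\geq\frac{\mathbf{1}_{\Theta_0}(T^u\theta)}{4M^2}\pair(\ev_\theta X,B^u\cK).\]
The integral of the left-hand side is $\varphi(u)-\varphi(u-\ell)$, where $\varphi(k):=a(k+M)-a(k-M)$ increases to $2M\alpha$. Its sum over $u\geq\ell$ is $\sum_{k=0}^{\ell-1}(2M\alpha-\varphi(k))=o(\ell)$. This proves \eqref{eq:gain}.

\emph{Step 2: exponentially small scales.} Fix an integer $C>1$ and take $\cK=\cK_V$. Capacities are at most $1$ and $\delta$ is arbitrary, so \eqref{eq:gain} gives
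\[\sum_{u=\ell}^{C\ell}\int\pair(\ev_\theta X,B^u\cK_V)\,d\theta=o(\ell).\]
By Lemma \ref{le:pairs} and \eqref{eq:start} we obtain the following analogue of \cite[Theorem 1.4]{Ho14}:
\begin{equation}\label{eq:hochman}\int H_{C\ell}(\ev_\theta X)\,d\theta\leq\alpha\ell+o(\ell).\end{equation}

\emph{Step 3: removing the phase.} We claim that there is $\kappa>0$ such that for all $\delta>0$, all $j$ and all $x$ in the $j$th summand of $F$,
\begin{equation}\label{eq:remez}\text{the set }\{\theta\colon|\ev_\theta x|<\delta|x|\}\text{ has measure }O(\delta^\kappa).\end{equation}
Let $\widetilde\Theta$ be the preimage of $\Theta$ in $\prod_e(\R\times K_e)$. Its identity component projects onto each $\R\times K_e$, because the flow is minimal on $\Theta_e$ and $K_e$ is connected. For $e\neq e'$ the map $(o_e,o_{e'})$ sends this component onto $\R^2$, because $c_e/c_{e'}$ is irrational.

On any coset of the identity component, $e^{-s_jo_e}Q_ek_ex_e$ is a linear combination of complex characters of modulus $e^{-s_jo_e}$. These moduli are different for different $e$. So if the sum over $e$ vanishes identically then so does each term, and $x=0$. Now for a finite-dimensional normed space of real-analytic functions on a connected manifold, the set $\{|f|<\delta\|f\|\}$ meets a given compact set in measure $O(\delta^\kappa)$, uniformly in $f$ (see \cite[Proposition 3.4]{KM}). Applying this on the closure of our fundamental domain proves \eqref{eq:remez}.

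There are $e^{O(\ell)}$ differences between possible values of $X$. By \eqref{eq:remez} there is $C'$ such that, for $\theta$ outside a set of measure $o(1)$, every graded component $x$ of every such difference satisfies $|\ev_\theta x|\geq e^{-C'\ell}|x|$. Choose $C$ with $s_1(C-1)\geq C'$. For these $\theta$ we have $H_\ell(X)\leq H_{C\ell}(\ev_\theta X)+O(1)$ by (E1). Hence \eqref{eq:hochman} yields
\begin{equation}\label{eq:formal}H_\ell(X)\leq\alpha\ell+o(\ell).\end{equation}

\emph{Step 4: all smaller scales.} By \eqref{eq:remez} there is a compact $\cK\subset V\setminus\{0\}$ such that each $x\in\cK_F$ satisfies $\ev_\theta x\in\cK$ for a set of $\theta$ of measure at least $\frac34$. Apply \eqref{eq:gain} with this $\cK$ and with $\delta=\frac14$. An exchangeable pair attaining $\pair(X,B^u\cK_F)$ does not depend on $\theta$. Applying $\ev_\theta$ to it and using Fubini's theorem, we see that the $u$th term of \eqref{eq:gain} is at least $\frac12\pair(X,B^u\cK_F)$. Lemma \ref{le:pairs} now gives $H(X)\leq H_\ell(X)+o(\ell)$. Together with \eqref{eq:start} and \eqref{eq:formal} this proves the lemma.
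\end{proof}

We deduce \eqref{eq:goal} by induction on $\dim V$, the case $V=\{0\}$ being trivial. If $U_0=\{0\}$ we use Lemma \ref{le:unsat}. Otherwise the inductive hypothesis supplies a subspace $U'$ for the system on $U_0^\perp$, and by Lemma \ref{le:sat} we may take $U=U_0\oplus U'$. Proposition \ref{pr:local} is proved.

\section{Proof of Theorem \ref{th:main}: the global part}\label{se:global}

Let $W$ be a profile with $W(1)=\R^m$, so that $\int_0^1\dim W(s)\,ds=m-|W|$. The $(i,k)$ term of $Y-S_n^W$ has norm $O(e^{-\chi_ik})$ and lies in $W(\chi_ik/n)$. Summing geometric series gives $e^{n\Lambda_W}(Y-S_n^W)=O(1)$. By (E1) and (E3),
\begin{equation}\label{eq:upper}H(Y;e^{-n})\leq H(Y;e^{-n\Lambda_W})+n(m-|W|)\leq H(S_n^W)+n(m-|W|)+O(1).\end{equation}
By Lemma \ref{le:conc}, it remains to show that $\liminf\frac1nH(Y;e^{-n})$ is at least the infimum in \eqref{eq:main}.

\subsection{Blocks and tiles}\label{ss:tiles}
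Divide $\{1,\ldots,r\}$ into \emph{classes} $\cc$, placing $i$ and $i'$ together when $\chi_i/\chi_{i'}$ is rational. For each class choose $\rho_\cc>0$ such that $b_i:=\rho_\cc/\chi_i$ is an integer for all $i\in\cc$. Let $R_\cc:=\bigoplus_{i\in\cc}R_i^{b_i}$, acting on $E_\cc:=\bigoplus_{i\in\cc}E_i$. After multiplying $\rho_\cc$ by an integer we may assume that the closed group $K_\cc$ generated by $R_\cc$ is connected. Every positive power of $R_\cc$ then generates the same closed group.

For integers $L\geq1$ and $b\geq0$ we define the \emph{block}
\[x^L_{\cc,b}:=\sum_{i\in\cc}\ \sum_{0\leq k<Lb_i}A^kP_i\dd_{bLb_i+k}\in E_\cc,\]
and call $bL\rho_\cc$ its \emph{depth}. It involves those digits $\dd_k$ for which $\chi_ik\in[bL\rho_\cc,(b+1)L\rho_\cc)$ for some $i\in\cc$. We have
\begin{equation}\label{eq:blocks}Y=\sum_{\cc,b}e^{-bL\rho_\cc}QR_\cc^{bL}x^L_{\cc,b}.\end{equation}
For a subspace $U\subseteq\R^m$ put $U^\cc:=\{x\in E_\cc\colon QK_\cc x\subseteq U\}$. For a profile $W$ let
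\[\cD_n^L(W):=\Big(x^L_{\cc,b}\bmod W(bL\rho_\cc/n)^\cc\Big)_{\cc,b}.\]

To study the entropy of this family we cut the chains of blocks linked by shared digits. Let $\mathcal{S}$ be the set of ratios $\chi_i/\chi_{i'}$ which are rational. Given $\cO\subset(0,\infty)$, call two of its points \emph{linked} if they are joined by a finite sequence in $\cO$ whose successive ratios lie in $\mathcal{S}$. The following is a form of Rokhlin's lemma.

\begin{lemma}\label{le:rokhlin}
For all $T,\eps>0$ there are a finite union of open intervals $\cO\subset(0,T)$ of length at least $T-\eps$, and a finite set $\Omega\ni1$ of positive rationals, such that the ratio of any two linked points lies in $\Omega$.
\end{lemma}

\begin{proof}
Let $\mathsf{p}_1,\ldots,\mathsf{p}_a$ be distinct primes such that every element of $\mathcal{S}$ has the form $\prod_l\mathsf{p}_l^{n_l}$, and let $K$ bound $\sum_l|n_l|$ for these elements. Let $N$ be large. By Kronecker's theorem there are $t_1,\ldots,t_a\geq1$ such that $t_j\log\mathsf{p}_l\equiv\beta_{jl}\pmod1$, where $|\beta_{jl}-\delta_{jl}/N|<1/(2aN)$. Define
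\[\cO:=\{x\in(1/N,T)\colon\operatorname{dist}(t_j\log x,\Z)>2K/N\text{ for all }j\}.\]
Its complement in $(0,T)$ has length $O(1/N)$. A step with ratio $\prod_l\mathsf{p}_l^{n_l}\in\mathcal{S}$ from a point of $\cO$ changes the fractional part of $t_j\log x$ by exactly $\sum_ln_l\beta_{jl}$. Summing along a sequence, the ratio $\prod_l\mathsf{p}_l^{n_l}$ of two linked points satisfies $|\sum_ln_l\beta_{jl}|<1$ for all $j$. Choosing $j$ to maximise $|n_j|$ gives $\max_l|n_l|<2N$.
\end{proof}

Call $\dd_k$ \emph{revealed} if $k/n\notin\cO$, and let $\cR_n$ be the family of revealed digits. If $W(T\chi_1)=\R^m$ then $\cD_n^L(W)$ involves at most $\eps n+O(1)$ revealed digits, so
\begin{equation}\label{eq:reveal}I\big(\cD_n^L(W);\cR_n\big)\leq\eps nH(\dd_0)+O(1).\end{equation}
Here and below $O(1)$ means bounded independently of $n$. Both $Y$ and the blocks are linear in the digits. Consequently, conditioning on $\cR_n$ has the same effect on their entropies as replacing the revealed digits by zero.

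Let $J$ be an open interval, and let $\cU$ be a finite set of positive numbers with rational ratios. We say that $\cU$ is \emph{closed over $J$} if the intervals $uJ$, $u\in\cU$, are disjoint subsets of $\cO$, and if for all $u\in\cU$ and $\gamma\in\mathcal{S}$ either $\gamma u\in\cU$ or $\gamma uJ\cap\cO=\emptyset$. In this case choose a \emph{period} $c>0$ such that $uc\in Lb_1\cdots b_r\Z$ for all $u\in\cU$. For each integer $l$ with $[cl,c(l+1))\subset nJ$, the $l$th \emph{tile} is the set of digits with indices in
\[\bigcup_{u\in\cU}u\,[cl,c(l+1)).\]

Suppose that a block of class $\cc$ involves, through $i\in\cc$, a digit with index in $u[cl,c(l+1))$. We then say that it is \emph{attached} to the tile. Since $\chi_iuc\in L\rho_\cc\Z$, its interval $[bL\rho_\cc,(b+1)L\rho_\cc)$ lies inside $\chi_iu[cl,c(l+1))$. The digits which it involves through $i'\in\cc$ therefore have indices in $(\chi_i/\chi_{i'})u[cl,c(l+1))$. By closedness they belong to the same tile or are revealed. Furthermore, increasing $l$ by one translates each of these index intervals by a whole number of blocks. Thus, \emph{once the revealed digits are set to zero, the lists of blocks attached to the successive tiles are i.i.d., and are independent of all other blocks.}

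\subsection{The entropy of a profile}
For profiles $W,W'$ let $d(W,W')$ be the length of the set where they differ. We define $W\cap W'$ and $W+W'$ pointwise, and put $(t\cdot W)(s):=W(s/t)$.

\begin{lemma}\label{le:g}
The limit $g_L(W):=\lim_n\frac1nH(\cD_n^L(W))$ exists, and $g_{L'}\leq g_L$ whenever $L$ divides $L'$. The function $g:=\inf_Lg_L$ is Lipschitz with respect to $d$ and satisfies
\[h\leq g,\qquad g(t\cdot W)=tg(W),\qquad g(W\cap W')+g(W+W')\leq g(W)+g(W').\]
\end{lemma}

\begin{proof}
Take $\cO$ from Lemma \ref{le:rokhlin}, with $T$ large. For $x\in\cO$ let $\cU(x)\subseteq\Omega$ be the set of $u$ such that $ux$ is linked to $x$. After removing finitely many points, $\cO$ splits into intervals $J$ such that $\cU(x)$ is constant on $J$ and $W$ is constant on every $\chi_iuJ$ with $u\in\Omega$. Keep those $J$ for which $\min\cU=1$. For each of them $\cU$ is closed over $J$, and the resulting intervals $uJ$ partition $\cO$ up to a finite set.

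All but $O(1)$ of the unrevealed digits therefore lie in tiles. There are finitely many kinds of tile, and the number of each kind is a constant multiple of $n$, up to $O(1)$. Hence $\frac1nH(\cD_n^L(W)\mid\cR_n)$ converges. By \eqref{eq:reveal}, and since $\eps$ is arbitrary, the limit $g_L(W)$ exists.

Apart from $O(1)$ blocks near the jumps of $W$, the family $\cD_n^L(W)$ determines $S_n^W$, and also determines $\cD_n^{L'}(W)$ when $L$ divides $L'$. So $h\leq g_L$, $g_{L'}\leq g_L$ and $g=\lim_Lg_{L!}$. The entries in which $\cD_n^L(W)$ and $\cD_n^L(W')$ differ involve at most $n\,d(W,W')\sum_i\chi_i^{-1}+O(1)$ digits. This gives a Lipschitz constant independent of $L$. Homogeneity follows from $\cD_n^L(t\cdot W)=\cD_{tn}^L(W)$. Finally, $\cD_n^L(W\cap W')$ is determined by the pair $(\cD_n^L(W),\cD_n^L(W'))$, and $\cD_n^L(W+W')$ is determined by either member of that pair. The last inequality is thus the submodularity of entropy.
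\end{proof}

The function $\Psi(W):=g(W)-|W|$ is also Lipschitz, homogeneous and submodular. From now on $C$ denotes constants which depend only on $A$, $Q$ and the law of the digits. We will show that for every $\eps\in(0,1)$ there is a profile $W^*$ with $W^*(1)=\R^m$ and
\begin{equation}\label{eq:lower}\liminf_{n\to\infty}\frac1nH(Y;e^{-n})\geq m+\Psi(W^*)-C\eps.\end{equation}
Since $h\leq g$, this will complete the proof of Theorem \ref{th:main}.

\subsection{A path of resolutions}
Call $W$ \emph{admissible} if $W(s)=\{0\}$ for $s<\eps$ and $W(1)=\R^m$. The admissible profiles form a complete metric space under $d$, since every Cauchy sequence has a subsequence which is eventually constant at almost every $s$. On this space $\Psi$ is bounded and continuous. By Ekeland's variational principle \cite{Ek} there is an admissible $W^*$ such that
\begin{equation}\label{eq:ekeland}\Psi(W)\geq\Psi(W^*)-\eps\,d(W,W^*)\quad\text{for all admissible }W.\end{equation}
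Let $\eps\leq s_1<\cdots<s_q\leq1$ be the eigenvalues of $\Lambda_{W^*}$, with eigenspaces $V_j$, and write $V_{\leq j}:=V_1\oplus\cdots\oplus V_j$. Let $W_t$ be the profile whose operator $\Lambda_t$ acts on $V_j$ as $\min\{ts_j,1\}$. Then $W_t=t\cdot W^*$ for $t\leq1$, and $\Lambda_{1/\eps}$ is the identity.

Take $\cO$ and $\Omega$ from Lemma \ref{le:rokhlin} with $T=1/\chi_1$. Let $\cU^*$ be the finite set of all numbers $\gamma s_j/\chi_i$ with $\gamma\in\Omega$. By removing finitely many points, divide $(\eps,1/\eps)$ into intervals $J=(t_0,t_1)$, called \emph{steps}, with the following properties:
\begin{enumerate}[(a)]
\item $1\notin J$, and $1\notin\chi_iuJ$ for all $i$ and all $u\in\cU^*$;
\item for $u\in\cU^*$, the interval $uJ$ is contained in $\cO$ or disjoint from it;
\item $yJ\cap y'J=\emptyset$ whenever $y\neq y'$ are of the form $\chi_iu$ with $u\in\cU^*$.
\end{enumerate}
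Having chosen the steps, fix $L$ such that
\begin{equation}\label{eq:L}\sum_J\big(g_L(W_{t_0})-g(W_{t_0})\big)\leq\eps.\end{equation}

For a given step, call $j$ \emph{active} if $s_jt_1\leq1$. By (a), all other $j$ satisfy $s_jt_0\geq1$. The profiles $W_{t_0}$ and $W_{t_1}$ differ only on the disjoint intervals $[s_jt_0,s_jt_1)$ with $j$ active, where they equal $V_{\leq j}$ and $V_{\leq j-1}$ respectively. Let $V$ be the graded space formed by the active $V_j$. For a graded $U\subseteq V$, let $W^U$ be the profile which equals $V_{\leq j-1}\oplus U_j$ on these intervals and $W_{t_0}$ elsewhere. Then
\begin{equation}\label{eq:vol}|W_{t_1}|-|W^U|=(t_1-t_0)\vol U.\end{equation}
The path has been chosen so that the following estimates hold for every $U$.

\begin{lemma}\label{le:opt}
If $t_1\leq1$ then $\Psi(W^U)\geq\Psi(W_{t_1})-C\eps(t_1-t_0)$. If $t_0\geq1$ then $\Psi(W^U)\geq\Psi(W_{t_0})-\eps(|W_{t_1}|-|W_{t_0}|)$.
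\end{lemma}

\begin{proof}
Suppose that $t_1\leq1$. The profile $t_1^{-1}\cdot W^U$ is within distance $m(1-t_0/t_1)$ of $W^*$. It becomes admissible, without moving further from $W^*$, when its values on $[\eps t_0/t_1,\eps)$ are replaced by $\{0\}$. By \eqref{eq:ekeland} and the Lipschitz property,
\[\Psi(t_1^{-1}\cdot W^U)\geq\Psi(W^*)-C\eps(1-t_0/t_1).\]
Multiplying by $t_1$ gives the first claim.

Suppose that $t_0\geq1$, and let $W:=t_0^{-1}\cdot W^U$. We have $W(s)\subseteq W^*(s)$ for $s<1/t_0$, and $W(s)=\R^m$ otherwise. Hence $W+W^*=t_0^{-1}\cdot W_{t_0}$. Also $W\cap W^*$ is admissible and lies within distance $(|W_{t_1}|-|W_{t_0}|)/t_0$ of $W^*$. By submodularity and \eqref{eq:ekeland},
\[\Psi(W)-\Psi(W+W^*)\geq\Psi(W\cap W^*)-\Psi(W^*)\geq-\eps\big(|W_{t_1}|-|W_{t_0}|\big)/t_0.\]
Multiplying by $t_0$ gives the second claim.
\end{proof}

\subsection{The entropy gained in one step}

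\begin{lemma}\label{le:step}
Fix a step, and write $\cD_0:=\cD_n^L(W_{t_0})$ and $\cD_1:=\cD_n^L(W_{t_1})$. There is a graded subspace $U\subseteq V$ such that
\begin{multline*}
H(Y;e^{-n\Lambda_{t_1}})-H(Y;e^{-n\Lambda_{t_0}})\\
\geq n\big(g(W^U)-g_L(W_{t_0})+|W_{t_1}|-|W^U|\big)-I(\cD_1;\cR_n\mid\cD_0)-o(n).
\end{multline*}
\end{lemma}

\begin{proof}
By (E3), the left-hand side does not increase if we condition on $\cR_n$ and $\cD_0$. We do so, and set the revealed digits to zero. Let $x'_{\cc,b}$ be the orthogonal projection of $x^L_{\cc,b}$ to $W_{t_0}(bL\rho_\cc/n)^\cc$. The difference $x^L_{\cc,b}-x'_{\cc,b}$ is determined by $\cD_0$. We may therefore replace $Y$ by the series $Y'$ obtained on substituting $x'_{\cc,b}$ into \eqref{eq:blocks}.

A term of $Y'$ of depth $ns$ has norm $O(e^{-ns})$ and lies in $W_{t_0}(s)$. It follows that $H(Y';e^{-n\Lambda_{t_0}})=O(1)$. It also follows that, for active $j$, only the blocks with depth in $[ns_jt_0,ns_jt_1)$ contribute to $\pi_{V_j}Y'$, up to an error $O(e^{-ns_jt_1})$. We now identify these contributions with a system of strands on $V$.

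For $t\in J$, let $\cU$ be the set of $u$ such that $ut$ is linked to some point $s_jt/\chi_i\in\cO$ with $j$ active. Then $\cU\subseteq\cU^*$, and by (b) it does not depend on $t$. Split $\cU$ into its commensurability classes $\cU_e$. By construction and (c), each is closed over $J$. Choose periods $c_e$ for them; these are pairwise incommensurable.

For each $e$ and active $j$, at most one class $\cc$ contains an $i$ with $s_j/\chi_i\in\cU_e$. If there is none, let the $j$th summand of $F_e$ be zero. Otherwise let it be $(V_{\leq j})^\cc$, and on it define
\[Q_e:=\pi_{V_j}Q,\qquad R_e:=R_\cc^{s_jc_e/\rho_\cc}.\]
The exponent is an integer multiple of $L$. After replacing $c_e$ by a multiple, $R_e$ generates a connected closed group. This group restricts to $K_\cc$ on the summand just defined. Let the $j$th component of $\xi_{e,l}$ be
\[\sum_{b=b_0}^{b_1-1}e^{-(b-b_0)L\rho_\cc}R_\cc^{(b-b_0)L}x'_{\cc,b},\qquad\text{where here }[b_0,b_1)=\frac{s_jc_e}{L\rho_\cc}\,[l,l+1).\]
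The blocks in this sum are attached to the $l$th tile of $\cU_e$. Let $\eta_{e,l}$ be the list of entries of $\cD_0$ which belong to blocks attached to that tile.

By (a) and (c), $W_{t_0}$ is constant on each interval $\chi_iuJ$. By \S\ref{ss:tiles}, the pairs $(\xi_{e,l},\eta_{e,l})$ are therefore independent, their law does not depend on $l$ or $n$, and they are independent of the remaining entries of $\cD_0$. They thus define a system of strands which does not depend on $n$. If $j$ is active and a class $\cc$ is paired with $j$ for no $e$, then all but $O(1)$ of its blocks with depth in $ns_jJ$ involve only revealed digits, and so vanish. Apart from $O(1)$ blocks, the contributions to $\pi_VY'$ described above consequently add up to
\[\sum_e\ \sum_{nt_0\leq c_el<nt_1}B^{c_el}Q_eR_e^l\xi_{e,l}.\]
By (E1), (E2) and Proposition \ref{pr:local}, there is a graded $U$ such that
\begin{equation}\label{eq:step}H(Y;e^{-n\Lambda_{t_1}})-H(Y;e^{-n\Lambda_{t_0}})\geq n(t_1-t_0)\Big(\vol U+\sum_eh_e(U)\Big)-o(n).\end{equation}

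It remains to compare $\sum_eh_e(U)$ with $g$. With $\cc$ as above, the $j$th summand of $\widehat{U}_e$ is $(V_{\leq j-1}\oplus U_j)^\cc$. Given $\delta>0$, choose $N$ such that the $N$th terms of the limits defining the $h_e(U)$ add up to at most $\sum_eh_e(U)+\delta$. Let $L'$ be a common multiple of $L$ and all of the integers $Ns_jc_e/\rho_\cc$ which arise, and put $\cD':=\cD_n^{L'}(W^U)$. Apart from $O(1)$ entries, $\cD'$ is determined by $\cR_n$, $\cD_0$ and the sums
\[\sum_{l=0}^{N-1}B^{c_el}R_e^l\xi_{e,Nk+l}\bmod\widehat{U}_e,\]
where $k$ ranges over $n(t_1-t_0)/(c_eN)+O(1)$ integers. Therefore
\[n(t_1-t_0)\Big(\sum_eh_e(U)+\delta\Big)\geq H(\cD'\mid\cD_0,\cR_n)-O(1).\]
We now return to the original, unconditioned digits. Apart from $O(1)$ entries, $\cD'$ is a function of $\cD_1$. Hence
\begin{align*}
H(\cD'\mid\cD_0,\cR_n)&\geq H(\cD')-H(\cD_0)-I(\cD_1;\cR_n\mid\cD_0)-O(1)\\
&\geq n\big(g(W^U)-g_L(W_{t_0})\big)-I(\cD_1;\cR_n\mid\cD_0)-o(n).
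\end{align*}
As $\delta$ is arbitrary, the lemma follows from \eqref{eq:vol} and \eqref{eq:step}.
\end{proof}

We finish by summing Lemma \ref{le:step} over the steps. The left-hand sides add up to at most $H(Y;e^{-n})$. In each step $\cD_0$ is a function of $\cD_1$. By the chain rule and \eqref{eq:reveal}, the mutual informations therefore add up to at most $C\eps n+O(1)$. Using \eqref{eq:L} and then Lemma \ref{le:opt}, we find that
\begin{align*}
\liminf_{n\to\infty}\frac1nH(Y;e^{-n})&\geq\sum_J\Big(\Psi(W^U)-\Psi(W_{t_0})+|W_{t_1}|-|W_{t_0}|\Big)-C\eps\\
&\geq\Psi(W^*)-\Psi(W_\eps)+m-|W_\eps|-C\eps.
\end{align*}
Since $\Psi(W_\eps)+|W_\eps|=\eps g(W^*)\leq C\eps$, this is \eqref{eq:lower}. Theorem \ref{th:main} is proved.

\section{The effect of resonance}\label{se:example}

The simplest resonant carpets already show why the dimension of a projection is not a routine calculation. Let $A=\operatorname{diag}(\frac13,\frac19)$, and let $\dd_k=(y_k,z_k)$ be uniformly distributed on $\{(0,0),(1,0),(0,1)\}$. Up to a rescaling of the axes, $\mu$ is a Bernoulli measure on a Bedford--McMullen carpet. By \cite{KP},
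\[\dim\mu=\frac{H(y_0)+H(\dd_0)}{2\log3}<1.\]
Each $S_n$ has rational co-ordinates. By Theorem \ref{th:line}, the image of $\mu$ under $(y,z)\mapsto y+tz$ therefore has dimension $\dim\mu$ for every irrational $t$.

Now take $Q(y,z)=y+z$. Then
\[QS_n=\sum_{0\leq k<n/\log3}3^{-k}\big(y_k+z_{k/2}\big),\]
where $z_{k/2}$ is omitted for odd $k$. No carries occur, so $H(QS_n)$ is the joint entropy of the coefficients. The coefficients with $k\geq1$ fall into independent chains indexed by $k,2k,4k,\ldots$ with $k$ odd. Below a large bound $M$, the number of chains with exactly $l$ terms is $2^{-l-1}M+O(1)$. Theorem \ref{th:line} gives
\[\dim Q_*\mu=\frac1{\log3}\sum_{l=1}^\infty\frac{H(y_1,\,y_2+z_1,\,\ldots,\,y_l+z_{l-1})}{2^{l+1}}.\]
If each sum $y_{i+1}+z_i$ were replaced by the pair $(y_{i+1},z_i)$, the right-hand side would become $\dim\mu$. Information is lost already for $l=2$, so $\dim Q_*\mu<\dim\mu$. Series of this kind were found by Kenyon, Peres and Solomyak \cite{KPS} for sets invariant under the multiplicative integers. With three exponents in the proportion $1:2:3$ the chains become two-dimensional arrays, and it is for such cases that Lemma \ref{le:rokhlin} is needed.

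\section{Proof of Theorem \ref{th:line}}\label{se:line}

Put $h_Q:=\limsup_n\frac1nH(QS_n)$. When $m=1$, a profile with $W(1)=\R$ equals $\{0\}$ on $[0,t)$ and $\R$ on $[t,\infty)$, for some $t\in[0,1]$. For this profile $S_n^W=QS_{tn}$, so Theorem \ref{th:main} gives
\[\dim Q_*\mu=\inf_{0\leq t\leq1}\big(th_Q+1-t\big)=\min\{1,h_Q\}.\]

Suppose that $Q$ is injective on the support of every $S_n$. Then $h_Q=\limsup_n\frac1nH(S_n)$. This is at least $\dim\mu$, as we see by applying Theorem \ref{th:main} to the identity map of $\R^d$ and the profile which vanishes on $[0,1)$. Hence $\dim Q_*\mu\geq\min\{1,\dim\mu\}$, and the reverse inequality holds because $Q$ is a Lipschitz map into $\R$. Finally, the union of the supports of the $S_n$ is countable. Injectivity can therefore fail only if $Q$ annihilates one of countably many nonzero vectors. This completes the proof.

\end{document}
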